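\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\Vert#1\Vert}

\begin{document}

\title[Wave maps below the critical exponent]{Well-posedness of wave maps for H\"older data below the critical Sobolev exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that wave maps from $\R^{1+n}$, $n\geq2$, into any compact manifold are locally well-posed for all data in $C^s\times C^{s-1}$, for a range of $s$ strictly below the critical Sobolev exponent $n/2$. In the plane, such data may have infinite energy on every open set. We also show that for curved targets $n/2$ is the exact threshold for the boundedness of the multilinear operators in the Picard expansion.
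\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the evolution of nonlinear waves whose initial data are measured in $L^\infty$ rather than in $L^2$. We work with the wave maps equation for a map $\phi$ from $\R^{1+n}$ to a Riemannian manifold. In local coordinates it reads
\begin{equation}\label{WM}
\Box\phi+\Gamma(\phi)(\partial^\alpha\phi,\partial_\alpha\phi)=0,\qquad \phi[0]:=(\phi,\partial_t\phi)|_{t=0}=(f,g),
\end{equation}
where $\Box=\partial^\alpha\partial_\alpha=\partial_t^2-\Delta$ and $\Gamma$ stands for the Christoffel symbols. The solution with smooth data $\eps u$ has a Taylor expansion $\sum_N\eps^N\Phi_N(u,\dots,u)$, with $\Phi_N$ symmetric and $N$-linear. Here $\Phi_1$ is the free wave, and the later terms are iterated Duhamel integrals, the simplest of which have the form
\[
\int_0^t\int_{\R^{nN}}m(\xi_1,\dots,\xi_N)\prod_{j=1}^N\Big(\widehat f_j(\xi_j)e^{ix\cdot\xi_j\pm it'|\xi_j|}\Big)e^{\pm i(t-t')|\xi_1+\dots+\xi_N|}\dd\xi_1\cdots\dd\xi_N\dd t'.
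\]
For each $t'$ this is a multilinear Fourier integral operator. With nonlinear wave equations in mind, S.~Rodr\'iguez-L\'opez, D.~Rule and W.~Staubach \cite{RRS} estimated such operators on products of $L^p$, $h^1$ and $\mathrm{bmo}$, extending the linear theorem of A.~Seeger, C.~Sogge and E.~Stein \cite{SSS}. Sharper bilinear estimates were found by T.~Kato, A.~Miyachi and N.~Tomita \cite{KMT}.

The question behind these works is whether information in $L^p$, $p\neq2$, allows one to solve equations which the $L^2$ theory cannot. For \eqref{WM} the reach of the latter is well understood. The equation is locally well-posed in $H^s\times H^{s-1}$ for $s>n/2$, by the work of S.~Klainerman with M.~Machedon and S.~Selberg \cite{KM,KS}. The scale-invariant case $s=n/2$ was treated by T.~Tao, D.~Tataru and others, see \cite{Tao,Tat}. For $s<n/2$, rescaling any solution which blows up shows that the $H^s$ norm cannot control the life-span. Since $C^s\subset H^r_{\mathrm{loc}}$ for $r<s$, H\"older data are covered when $s>n/2$, and the problem is to go lower.

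\begin{defn}
With $P_\lambda$, $\lambda=1,2,4,\dots$, denoting the Littlewood--Paley projections, set $\norm{f}_{C^s}=\sup_\lambda\lambda^s\norm{P_\lambda f}_{L^\infty}$ and
\[
\norm{(f,g)}_{\XX^s}=\sup_\lambda\big(\lambda^s\norm{P_\lambda f}_{L^2\cap L^\infty}+\lambda^{s-1}\norm{P_\lambda g}_{L^2\cap L^\infty}\big).
\]
\end{defn}

\begin{defn}
Let $M$ be a smooth compact Riemannian manifold without boundary, isometrically embedded in a Euclidean space, and let $\Pi(y)$ be the orthogonal projection onto $T_yM$. For $s>1/2$, a \emph{datum of class $C^s$} is a pair $(\phi_0,\phi_1)\in C^s\times C^{s-1}$ such that $\phi_0$ takes values in $M$ and $\Pi(\phi_0)\phi_1=\phi_1$. Its \emph{size} is its norm in $C^s\times C^{s-1}$.
\end{defn}

Our main result is the following.

\begin{thm}\label{thm:main}
For each $n\geq2$ there is $\delta_n>0$ with the following property. Let
\[
\frac n2-\delta_n<s<\frac n2,
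\]
let $M$ be as above and let $K>0$. Then there is $T>0$ such that to every datum of class $C^s$ and size at most $K$ corresponds a map $\phi\colon[-T,T]\times\R^n\to M$ which attains this datum and satisfies:
\begin{enumerate}
\item[(i)] $\phi$ is H\"older continuous of order $1/(n+1)$, and $(\phi,\partial_t\phi)\in C([-T,T];H^r_{\mathrm{loc}}\times H^{r-1}_{\mathrm{loc}})$ for all $r<s$;
\item[(ii)] if the datum is smooth, then $\phi$ is smooth and is the classical wave map;
\item[(iii)] if a sequence of data of size at most $K$ converges in the sense of distributions, then the corresponding maps converge to that of the limit, locally uniformly and in the Sobolev topologies of \emph{(i)}.
\end{enumerate}
\end{thm}

Every datum of class $C^s$ is the limit of a bounded sequence of smooth data, so $\phi$ is the unique limit of smooth wave maps. This is the notion of solution used at the critical regularity in \cite{Tat}. For $n\geq3$ one can take $r=1$, and so $\phi$ also solves the equation in the sense of distributions.

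One might hope to prove Theorem \ref{thm:main} by estimating the operators $\Phi_N$. Our second result rules this out.

\begin{thm}\label{thm:counter}
Let $n\geq2$ and $s<n/2$. Suppose that $\Gamma(0)=0$ and that the curvature tensor does not vanish at $0$. Then there is an $N$ for which the estimate
\begin{equation}\label{multi}
\sup_{0\leq t\leq1}\Big(\norm{\Phi_N(u_1,\dots,u_N)}_{L^2\cap L^\infty}+\norm{\partial_t\Phi_N(u_1,\dots,u_N)}_{H^{-1}}\Big)\leq C\prod_{j=1}^N\norm{u_j}_{\XX^s}
\end{equation}
fails for every $C$.
\end{thm}

For $s>n/2$, \eqref{multi} holds for all $N$ by \cite{KM,KS}. Thus the multilinear estimates stop at $n/2$, while well-posedness continues.

Let us place Theorem \ref{thm:main} among earlier results. To our knowledge it is the first well-posedness theorem for wave maps, with $n\geq2$, which covers a whole Sobolev or Besov class with fewer than $n/2$ derivatives. It needs no smallness, symmetry or randomness. For equations with power nonlinearities, data in $L^p$-based spaces were treated by J.~Rozendaal and R.~Schippa \cite{RS}, using local smoothing and iteration. For geometric wave equations, the critical Sobolev exponent has been crossed with random data: by J.~Krieger, J.~L\"uhrmann and G.~Staffilani \cite{KLS} for the Maxwell--Klein--Gordon system, and by B.~Bringmann, L\"uhrmann and Staffilani \cite{BLS} for wave maps with $n=1$. The number $\delta_n$ which our proof gives is small, and we do not determine the optimal one. Below $s=(n-1)/2$ even free waves need not be bounded \cite{Mi}.

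The obstruction behind Theorem \ref{thm:counter} is that a wave with bounded data can focus along an entire light ray, where it rotates waves of higher frequency through a large angle. Such a rotation has large Taylor coefficients, but it is an isometry, and the proof of Theorem \ref{thm:main} is arranged to use this.

The argument has three steps. First, as in \cite{Tat}, we truncate the data at frequency $e^h$ and differentiate the solution in $h$. We use the moving frame formulation of J.~Shatah and M.~Struwe \cite{SS}, with a frame that is parallel in $h$, by analogy with Tao's caloric gauge \cite{Tao2}. The derivative $V$ then solves a linear equation whose coefficients are determined by smaller values of $h$. Next, we prove an energy estimate for this equation which tolerates a large connection. Finally, we write $V$ as a Fourier integral operator acting on the data, with parallel transport along light rays as its leading amplitude, plus a smoother remainder. This last splitting is borrowed from the adapted linear evolutions of the probabilistic works \cite{Br,KLS}. The role of randomness is taken over by local smoothing and by a bilinear estimate for waves with bounded data.

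Section \ref{sec:prelim} fixes the notation and Section \ref{sec:free} contains the estimates for free waves. Theorem \ref{thm:counter} is proved in Section \ref{sec:counter}. In Section \ref{sec:decomp} we introduce $V$ and the bounds to be propagated. These are established in Sections \ref{sec:coeff}, \ref{sec:lin} and \ref{sec:V}, and Theorem \ref{thm:main} is deduced in Section \ref{sec:limit}.

\section{Definitions and preliminaries}\label{sec:prelim}

We write $s=n/2-\delta$ and $\delta_1=\delta^{1/2}$. Outside Section \ref{sec:counter}, $\delta$ is small in terms of $n$, and an exponent $O(\delta_1)$ is one bounded by $C(n)\delta_1$. The constants in $\lesssim$ may depend on $n$, $\delta$, the metric and the number of derivatives taken. When a frequency $\mu$ has been fixed, $X\lessapprox Y$ means that $X\leq C_\epsilon\mu^\epsilon Y$ for every $\epsilon>0$.

Space-time norms $L^qL^r$ and $L^r_{t,x}$ are taken over $I\times\R^n$, $I=[0,1]$, and $\norm{\cdot}_r$ is the norm of $L^r(\R^n)$. The symbol $\partial$ denotes space-time derivatives and $\nabla$ spatial ones. Fix a smooth radial $\varphi$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Put $P_{\leq\lambda}=\varphi(D/\lambda)$ for $\lambda>0$, $P_1=P_{\leq1}$, and $P_\lambda=P_{\leq\lambda}-P_{\leq\lambda/2}$ for dyadic $\lambda\geq2$. The \emph{spectrum} of a function is the support of its spatial Fourier transform. A function \emph{has frequency} $\nu$ if $\langle\xi\rangle\approx\nu$ on its spectrum.

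We set $\gamma=1/(n+1)$ and $\sigma=6\gamma/5$, and use the following exponents.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccccc}
 & p & \ell & a & a' & b\\ \hline
n=2 & 4 & 0 & \frac34 & \frac38 & 1\\
n\geq3 & \frac{2(n+1)}{n-1} & \frac12-\gamma & \frac{n-1}2 & \frac12 & \frac{n-1}2+\frac{4\gamma}3
\end{array}
\]
Note that $\sigma<a<b<n$, that $b\geq1$ and that $a+\sigma>1$.

The Strichartz estimates \cite{KT}, combined with the inequalities of Bernstein and H\"older, give the following.

\begin{lem}\label{lem:str}
There is $q>2$ such that, if $u,G_1,G_2$ have frequency $\nu$ and $\Box u=G_1+G_2$, then $\mathbf u=(u,\nu^{-1}\partial u)$ satisfies
\begin{multline*}
\norm{\mathbf u}_{L^\infty L^2}+\nu^{-a-\delta}\norm{\mathbf u}_{L^qL^\infty}+\nu^{-a'}\norm{\mathbf u}_{L^p_{t,x}}\\
\lesssim\norm{\mathbf u(0)}_2+\nu^{-1}\norm{G_1}_{L^1L^2}+\nu^{a-1+\delta}\norm{G_2}_{L^2L^1}.
\end{multline*}
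\end{lem}

Let $\Box^{-1}G$ be the solution of $\Box u=G$ with zero data. With $\mathbf u$ as in the lemma, define
\begin{gather*}
\norm{u}_{S_\nu}=\norm{\mathbf u}_{L^\infty L^2}+\nu^{-a-\delta_1}\norm{\mathbf u}_{L^2L^\infty}+\nu^{-a'-\delta_1}\norm{\mathbf u}_{L^p_{t,x}},\\
\norm{v}_S=\sup_\nu\nu^\sigma\norm{P_\nu v}_{S_\nu},\qquad
\norm{G}_\NN=\sup_\nu\nu^{\sigma+\delta_1}\norm{\Box^{-1}P_\nu G}_{S_\nu}.
\end{gather*}
In particular $\norm{G}_\NN\lesssim\norm{G}_{L^1L^2}$. An integration by parts in Duhamel's formula and Bernstein's inequality give the crude bound
\begin{equation}\label{crude}
\norm{\Box^{-1}P_\nu\partial G}_{S_\nu}\lesssim\nu^{n/2}\norm{P_\nu G}_{L^\infty L^2}.
\end{equation}
For $E=L^qL^r$ and $k\leq k'$ we shall also use the standard interpolation inequality
\begin{equation}\label{interp}
\norm{\partial^kF}_E\lesssim\norm{F}_E^{1-k/k'}\Big(\sum_{j\leq k'}\norm{\partial^jF}_E\Big)^{k/k'}.
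\end{equation}

We turn to the geometry. Until the last subsection the target is $\R^d$, with a smooth metric which is Euclidean outside a compact set. A \emph{smooth solution} is a solution in $C^\infty(I;H^\infty)$. We recall from the classical theory \cite{So} that the set of $H^\infty$ data which have a smooth solution is open, and that the solution depends smoothly on the data. Moreover, a bound for $\norm{\partial\phi}_{L^\infty_{t,x}}$ controls all Sobolev norms of $\phi$ in terms of those of the data.

Let $e$ be an orthonormal frame along a smooth solution $\phi$. In this frame, let $\psi_\alpha$ be the components of $\partial_\alpha\phi$, let $\RR$ be the curvature tensor, and let $\DD_\alpha=\partial_\alpha+A_\alpha$ be the covariant derivative. The matrices $A_\alpha$ are real and antisymmetric, and
\begin{equation}\label{frame}
\DD^\alpha\psi_\alpha=0,\qquad\DD_\alpha\psi_\beta=\DD_\beta\psi_\alpha,\qquad[\DD_\alpha,\DD_\beta]=\RR(\psi_\alpha,\psi_\beta).
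\end{equation}
The curvature and its covariant derivatives on the target are bounded, and each $\DD_\alpha$ which falls on one of them produces a factor $\psi_\alpha$. The derivative $X$ of a family of solutions with respect to a parameter satisfies the linearised equation $\LL X=0$, where
\begin{equation}\label{jacobi}
\begin{gathered}
\LL=\DD^\alpha\DD_\alpha+J=\Box+2A\cdot\partial+Q,\qquad A\cdot\partial=A^\alpha\partial_\alpha,\\
JX=\RR(X,\psi^\alpha)\psi_\alpha,\qquad Q=\partial^\alpha A_\alpha+A^\alpha A_\alpha+J.
\end{gathered}
\end{equation}

Finally, for any antisymmetric $A$, if $Z=(Z_0,\dots,Z_n)$ satisfies
\begin{equation}\label{system}
\DD^\alpha Z_\alpha=\mathcal E_0,\qquad\DD_0Z_j-\DD_jZ_0=\mathcal E_j\quad(1\leq j\leq n),
\end{equation}
then integration by parts gives the energy identity
\begin{equation}\label{energy}
\frac{\mathrm d}{\mathrm dt}\norm{Z}_2^2=2\,\mathrm{Re}\int\sum_{\alpha=0}^n\mathcal E_\alpha\cdot\overline{Z_\alpha}\dd x.
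\end{equation}
This applies to $Z=\DD X$, with $\mathcal E_0=\DD^\alpha\DD_\alpha X$ and $\mathcal E_j=[\DD_0,\DD_j]X$.

\section{Linear and bilinear estimates for waves with bounded data}\label{sec:free}

In this section $\mu$ is large and $f$ has frequency $\mu$. For $\mu^{-1/2}\leq\theta\leq1$ and $\omega\in\mathbb S^{n-1}$, a \emph{$(\theta,\omega)$-plate} is a box with side $\theta^2$ in the direction $\omega$ and $\theta$ in the others. Let $\norm{F}_{\theta,\omega}$ be the supremum of $|R|^{-1/2}\norm{F}_{L^2(R)}$ over such plates $R$. Put $\chi_{\theta,\omega}(\xi)=\varphi(\theta^{-1}(\xi/|\xi|-\omega))$ and
\[
\norm{f}_\CC=\norm{f}_2+\sup_{\theta,\omega}\norm{\chi_{\theta,\omega}(D)f}_{\theta,\omega}.
\]
This is a single-frequency version of the Carleson-type norm dual to the Hardy space for Fourier integral operators \cite{Sm,HPR}.

Let $\Sigma$ be the class of symbols $q(x,\xi)$, supported where $|\xi|\approx\mu$, with
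\[
|\partial_x^\alpha\partial_\xi^\beta(\xi\cdot\nabla_\xi)^kq|\lesssim\mu^{(|\alpha|-|\beta|)/2}.
\]
Let $\Sigma(\theta,\omega)$ consist of those supported where $|\xi/|\xi|-\omega|\lesssim\theta$. By the Calder\'on--Vaillancourt theorem and rescaling, symbols in $\Sigma$ give uniformly bounded operators on $L^2$. A \emph{partition into $\theta$-caps} is a smooth angular partition of unity $\{\chi_\tau\}$ on $|\xi|\approx\mu$, with $\chi_\tau\in\Sigma(\theta,\omega_\tau)$ and $\theta$-separated centres $\omega_\tau$.

\subsection{Linear estimates}

\begin{lem}\label{lem:C}
\begin{enumerate}
\item[(a)] $\norm{f}_\CC\lessapprox\norm{f}_2+\norm{f}_\infty$.
\item[(b)] If $q\in\Sigma(\theta,\omega)$, then $\norm{q(x,D)e^{it|D|}f}_{\theta,\omega}\lessapprox\langle t\rangle^n\norm{f}_\CC$ for $t\in\R$.
\item[(c)] If $q\in\Sigma$ has spectrum in $|\eta|\lesssim\mu^{1/2}$ as a function of $x$, then $\norm{q(x,D)e^{it|D|}f}_\CC\lessapprox\norm{f}_\CC$ for $|t|\leq1$.
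\end{enumerate}
\end{lem}

\begin{proof}
We first show that, for $q\in\Sigma(\theta,\omega)$,
\begin{equation}\label{local}
\norm{q(x,D)e^{it|D|}F}_{\theta,\omega}\lessapprox\langle t\rangle^n\norm{F}_{\theta,\omega}.
\end{equation}
Take $\omega=e_1$. The kernel of the operator is a multiple of $\int e^{i(x-y+t\omega)\cdot\xi}e^{it(|\xi|-\xi_1)}q\dd\xi$. Since $\mu^{-1}\leq\theta^2$, each application of $\theta^{-2}\partial_{\xi_1}$, or of $\theta^{-1}\partial_{\xi_j}$ with $j\geq2$, to $e^{it(|\xi|-\xi_1)}q$ costs a factor $O(\langle t\rangle)$. Integrating by parts, we see that for $x$ in a plate $R$ the values of $F$ outside the $\mu^\epsilon\langle t\rangle$-fold dilate of $R+t\omega$ contribute $O(\mu^{-1}\langle t\rangle^n\norm{F}_{\theta,\omega})$. The dilate is covered by $O((\mu^\epsilon\langle t\rangle)^n)$ plates, and on it we use $L^2$ boundedness. This proves \eqref{local}, and with it (a).

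For (b), split $q$ into $O(1)$ pieces, each supported where some $\chi_{\theta,\omega'}$ with $|\omega'-\omega|\lesssim\theta$ equals one. The norms $\norm{\cdot}_{\theta,\omega}$ and $\norm{\cdot}_{\theta,\omega'}$ are comparable, so we may apply \eqref{local} to $F=\chi_{\theta,\omega'}(D)f$. For (c), note that $\chi_{\theta,\omega}(D)q(x,D)=\chi_{\theta,\omega}(D)(q\chi_{C\theta,\omega})(x,D)$ for a large $C$, and use \eqref{local} and (b).
\end{proof}

\begin{lem}\label{lem:free}
We have
\begin{equation}\label{Lp}
\norm{f}_\infty\lessapprox\mu^{\frac{n-1}2}\norm{f}_\CC,\qquad\norm{e^{it|D|}f}_{L^p_{t,x}}\lessapprox\mu^\ell\norm{f}_\CC.
\end{equation}
If $H(x)$ has spectrum in $|\eta|\lesssim\lambda$, where $\lambda\geq1$, then
\begin{equation}\label{morrey}
\norm{Hf}_2\lessapprox\min(\lambda,\mu)^{\frac{n-1}2}\norm{H}_2\norm{f}_\CC.
\end{equation}
\end{lem}

\begin{proof}
Let $\norm{f}_\CC=1$. Let $q(\xi)\in\Sigma(\theta,\omega)$ and $f_q=q(D)e^{it|D|}f$. When $\theta=\mu^{-1/2}$, the spectrum of $f_q$ lies in a fixed dilate of the box dual to a plate, so $\norm{f_q}_\infty\lesssim\norm{f_q}_{\theta,\omega}\lessapprox\langle t\rangle^n$. Splitting a general $q$ into $\mu^{-1/2}$-caps gives
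\begin{equation}\label{cap}
\norm{f_q}_\infty\lessapprox\langle t\rangle^n(\theta\mu^{1/2})^{n-1}.
\end{equation}
This contains the first bound in \eqref{Lp}, and hence \eqref{morrey} for $\lambda\gtrsim\mu$.

Now let $1\leq\rho\leq\mu$ and $\theta=\max(1/\rho,\rho/\mu)$, and let $\eta^\perp$ be the component of $\eta$ orthogonal to $\omega$. We claim that, if $H$ has spectrum in $\{|\eta|\lesssim\rho^2,\ |\eta^\perp|\lesssim\rho\}$, then
\begin{equation}\label{block}
\norm{Hf_q}_2\lessapprox\langle t\rangle^n(\rho\theta)^{\frac{n-1}2}\norm{H}_2.
\end{equation}
For $\rho\geq\mu^{1/2}$ this is \eqref{cap}. Otherwise $\rho\theta=1$, and $\sum_R|R|\sup_R|H|^2\lesssim\norm{H}_2^2$ for a tiling by plates, so Lemma \ref{lem:C}(b) applies. To obtain \eqref{morrey} for $\lambda\ll\mu$, take $\rho=\lambda$ and split $f$ into $O(\theta^{1-n})$ $\theta$-caps. Since $\lambda/\mu\leq\theta$, the products of these pieces with $H$ have boundedly overlapping spectra, and we sum the squares of \eqref{block}.

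For the $L^p$ bound, fix $\chi\in\mathcal S(\R)$ with $\chi\geq1$ on $I$ and $\widehat\chi$ compactly supported. Put $F=\chi(t)e^{it|D|}f$, and let $F=\sum F_\varsigma$ be its partition into $\mu^{-1/2}$-caps. In the rest of the proof, norms are over $\R^{1+n}$. We have $\sum\norm{F_\varsigma}_{L^2}^2\lesssim1$ and $\norm{F_\varsigma}_{L^\infty}\lessapprox1$. If $n\geq3$, the decoupling theorem for the cone \cite{BD} gives
\[
\norm{F}_{L^p}\lessapprox\Big(\sum\norm{F_\varsigma}_{L^p}^2\Big)^{1/2}\lesssim\mu^{\frac{n-1}2(\frac12-\frac1p)}\Big(\sum\norm{F_\varsigma}_{L^p}^p\Big)^{1/p}\lessapprox\mu^\ell.
\]
If $n=2$, we use \cite[Theorem 1.3]{GWZ}, which after rescaling states that
\[
\norm{F}_{L^4}^4\lessapprox\sum_\theta\sum_\tau\sum_U|U|^{-1}\Big(\int_U\sum_{\varsigma\subset\tau}|F_\varsigma|^2\Big)^2.
\]
Here $\theta\in[\mu^{-1/2},1]$ is dyadic, the $\varsigma$ are grouped into $\theta$-caps $\tau$, and $U$ runs over a tiling by $1\times\theta\times\theta^2$ boxes with long side along $(1,-\omega_\tau)$ and short side along $(1,\omega_\tau)$. Each time slice of $U$ lies in $O(1)$ plates, and $\sum_{\varsigma\subset\tau}\pm\chi_\varsigma\in\Sigma(\theta,\omega_\tau)$ for every choice of signs. Averaging Lemma \ref{lem:C}(b) over the signs gives $\int_U\sum_{\varsigma\subset\tau}|F_\varsigma|^2\lessapprox|U|$. Hence $\norm{F}_{L^4}^4\lessapprox\sum\norm{F_\varsigma}_{L^2}^2\lesssim1$.
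\end{proof}

\subsection{A bilinear estimate}

For $\lambda\leq\mu^{1/2}$, the time integral in Duhamel's formula improves \eqref{morrey} by half a derivative. The orthogonality argument which shows this is related to the proofs of the Kakeya-type estimates in \cite{MSS,GWZ}. Put $\beta_\lambda=\lambda^{(n-2)/2}(1+\lambda\mu^{-1/2})$.

\begin{prop}\label{prop:bil}
If $H(t,x)$ has spectrum in $|\eta|\lesssim\lambda$, where $1\leq\lambda\ll\mu$, then
\[
\Big\Vert\int_0^1e^{-it|D|}\big(H(t)\,e^{it|D|}f\big)\dd t\Big\Vert_2\lessapprox\beta_\lambda\norm{H}_{L^2_{t,x}}\norm{f}_\CC.
\]
\end{prop}

\begin{proof}
Let $\norm{f}_\CC=1$. By \eqref{morrey} and a dyadic decomposition, we may assume that $\lambda$ is large and that $\lambda/2\leq|\eta|\leq2\lambda$ on the spectrum of $H$. Extend $H$ by zero and divide it by the cut-off $\chi$ of the previous proof. It then suffices to estimate
\[
T(H,f)=\int_\R\chi(t)e^{-it|D|}\big(H(t)\,e^{it|D|}f\big)\dd t,\qquad H\in L^2(\R^{1+n}).
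\]
Denote the frequency variable of $f$ by $\xi$, and those of $H$ by $(\eta_0,\eta)$.

Let $\rho_j=2^j\lambda^{1/2}$ for $0\leq j\leq j_*$, where $\lambda/2<\rho_{j_*}\leq\lambda$, and let $\theta_j=\max(1/\rho_j,\rho_j/\mu)$. Note that $\lambda\theta_j\leq\rho_j$. Take a partition into $\theta_j$-caps and a large constant $C_0$, and put
\[
m_j(\xi,\eta)=\sum_\tau\chi_\tau(\xi)\,\mathbf 1\{|\eta^\perp|\leq C_0\rho_j\},
\]
where $\eta^\perp$ refers to $\omega_\tau$. Then $1=m_{j_*}=m_0+\sum_{j\geq1}(m_j-m_{j-1})$ at the relevant frequencies. If a $\theta_j$-cap meets a $\theta_{j-1}$-cap, the two values of $|\eta^\perp|$ differ by $O(\lambda\theta_j)=O(\rho_j)$. Using the product of the two partitions, we can therefore write $T(H,f)$ as a sum of $O(\log\mu)$ expressions
\[
\sum_\tau T(r_\tau(D)H,q_\tau(D)f),
\]
one for each $(\rho,\theta)=(\rho_j,\theta_j)$. Here $q_\tau\in\Sigma(\theta,\omega_\tau)$, and the $\omega_\tau$ are $\theta$-separated up to bounded multiplicity. The multiplier $r_\tau$ is bounded by one, and is supported where $|\eta^\perp|\approx\rho$ if $j\geq1$, and where $|\eta^\perp|\lesssim\rho$ if $j=0$.

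Fix $j$. On the support of $q_\tau(\xi)r_\tau(\eta)$, the direction of $\xi+y\eta$ is within $O(\theta)$ of $\omega_\tau$ for $0\leq y\leq1$. So the terms of the sum are almost orthogonal, and
\[
|\xi+\eta|-|\xi|=\eta\cdot\omega_\tau+O(\rho\theta+\lambda\theta^2)=\eta\cdot\omega_\tau+O(\rho\theta).
\]
The time integral vanishes unless $\eta_0=|\xi+\eta|-|\xi|+O(1)$, and $\rho\theta\geq1$. Hence $r_\tau(D)H$ may be replaced by its Fourier restriction $H_\tau$ to the slab $|\eta_0-\eta\cdot\omega_\tau|\lesssim\rho\theta$.

A point $(\eta_0,\eta)$ belongs to the Fourier support of $O(\theta^{2-n})$ of the $H_\tau$. Indeed, let $\alpha$ be the angle between $\eta$ and $\omega_\tau$. If $j\geq1$, then $|\eta|\sin\alpha\approx\rho$ and $|\eta|\cos\alpha=\eta_0+O(\rho\theta)$, which confines $\alpha$ to an interval of length $O(\theta)$. If $j=0$, then $\sin\alpha\lesssim\lambda^{-1/2}=\theta$. By \eqref{block},
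\[
\Big\Vert\sum_\tau T(H_\tau,q_\tau(D)f)\Big\Vert_2^2\lessapprox(\rho\theta)^{n-1}\sum_\tau\norm{H_\tau}_{L^2}^2\lesssim\rho^{n-2}(\rho\theta)\norm{H}_{L^2}^2\leq\beta_\lambda^2\norm{H}_{L^2}^2.\qedhere
\]
\end{proof}

For $\zeta(t,x)$ of frequency $\mu$, put $\norm{\zeta}_\WW=\norm{\zeta}_{L^\infty\CC}+\norm{(\partial_t-i|D|)\zeta}_{L^1\CC}$. By Duhamel's formula and Lemma \ref{lem:C}(c), $\zeta$ is a superposition of truncated free waves $\mathbf 1_{t>t'}e^{it|D|}f_{t'}$, with total $\CC$ norm $\lessapprox\norm{\zeta}_\WW$. So the $L^p$ bound in \eqref{Lp} and Proposition \ref{prop:bil} hold with $\zeta$ and $\norm{\zeta}_\WW$ in place of $e^{it|D|}f$ and $\norm{f}_\CC$.

\begin{cor}\label{cor:bil}
For $H$ as in \emph{Proposition \ref{prop:bil}},
\[
\mu\norm{\Box^{-1}(H\zeta)}_{S_\mu}\lessapprox\Big(\beta_\lambda\norm{(H,\lambda^{-1}\partial H)}_{L^2_{t,x}}+\mu^{-1}\norm{H}_{L^\infty_{t,x}}\Big)\norm{\zeta}_\WW.
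\]
\end{cor}

\begin{proof}
Let $G=H\zeta$ and $u=\int_0^te^{i(t-t')|D|}(2i|D|)^{-1}G\dd t'$. If the integral is taken over all of $I$, the required Strichartz bounds follow from Proposition \ref{prop:bil} and Lemma \ref{lem:str}. The Christ--Kiselev lemma \cite{CK} states that an integral operator bounded from a Banach-valued $L^2_t$ to a Banach-valued $L^q_t$, $q>2$, remains bounded when its kernel is restricted to $t'<t$. Applied to the dependence on $H$, it gives these bounds for $u$ itself. In $\partial_tu=i|D|u+(2i|D|)^{-1}G$, the last term is estimated by $\mu^{-1}\norm{H}_{L^\infty_{t,x}}$ times the Strichartz norms of $\zeta$.

It remains to apply Lemma \ref{lem:str} to $u-\Box^{-1}G$. Its data are $(0,(2i|D|)^{-1}G(0))$, and its source is $(2i|D|)^{-1}$ applied to
\[
(\partial_t-i|D|)G=(\partial_tH)\zeta-i[|D|,H]\zeta+H(\partial_t-i|D|)\zeta.
\]
As $\zeta$ and $G$ have frequency $\mu$, the commutator is an average, with bounded total mass, of products of translates of $\nabla H$ and $\zeta$. By \eqref{morrey}, the $L^1L^2$ norm of the right-hand side is $\lessapprox(\lambda^{(n-1)/2}\norm{\partial H}_{L^2_{t,x}}+\norm{H}_{L^\infty_{t,x}})\norm{\zeta}_\WW$. This suffices, since $\mu^{-1}\lambda^{(n+1)/2}\leq\beta_\lambda$.
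\end{proof}

\section{A counter-example to the multilinear estimates for $s<n/2$}\label{sec:counter}

Here we prove Theorem \ref{thm:counter}. Suppose that \eqref{multi} holds for every $N$. After a linear change of coordinates, the metric is the identity at $0$ and, for some unit vector $\mathsf v$,
\[
\RR_{12}\mathsf v\neq0,\qquad\text{where }\RR_{12}=\partial_1\Gamma_2(0)-\partial_2\Gamma_1(0),\quad\Gamma_j=(\Gamma^i_{jk})_{i,k}.
\]
All asymptotic notation in this section refers to $\lambda\to\infty$.

We first construct a wave which focuses along a ray. Let $\vartheta(\xi)=|\xi|+\xi_1$, let $\chi_1\geq0$ be a non-zero bump function supported close to $e_1/4$, and put
\[
\mathsf u(t,x)=\int e^{i\lambda(x\cdot\xi+t|\xi|-\vartheta(\xi)^2/2)}\chi_1(\xi)\dd\xi.
\]
The Hessian $\nabla\vartheta\otimes\nabla\vartheta+\vartheta\nabla^2|\xi|$ of $\vartheta^2/2$ is positive definite near $e_1/4$. By stationary phase and Plancherel's theorem, $\norm{\mathsf u(0)}_{L^2\cap L^\infty}\lesssim\lambda^{-n/2}$. Thus the free wave $y=(\mathrm{Re}\,\mathsf u,\mathrm{Im}\,\mathsf u,0,\dots,0)$ has data $u$ with $\norm{u}_{\XX^s}\lesssim\lambda^{-\delta}$. Also $|\partial^ky|\lesssim\lambda^k$. On the ray $x=te_1$ the phase depends only on $\vartheta$, and stationary phase in that variable gives
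\[
\mathsf u(t,te_1)=c\lambda^{-1/2}e^{i\lambda t^2/2}\big(\chi_2(t)+O_{C^1}(\lambda^{-1})\big),
\]
where $c\neq0$ and $\chi_2\in C_c^\infty(0,1)$ is the push-forward of $\chi_1$ under $\vartheta$. So along this ray $y=o(1)$, while $\int_0^1y^1\dot y^2\dd t$ tends to a number $c_1>0$.

Let $\phi$ be the solution with data $\eps u$. A subscript $k$ will denote the Taylor coefficient of $\eps^k$. The spectrum of $\phi_k$ lies in $|\xi|\lesssim k\lambda$, so \eqref{multi} and Bernstein's inequality give
\begin{equation}\label{phik}
|\phi_k|\lesssim\lambda^{-k\delta},\qquad|\partial\phi_k|\lesssim\lambda^{n-k\delta}.
\end{equation}
Let $\mu=\lambda^{2n+10}$. Take $\chi_3\in\mathcal S$ with compact spectrum and $\norm{\chi_3}_2=1$, and put
\[
\mathsf a_0(t,x)=\lambda^{3n/2}\chi_3(\lambda^3(x-te_1))\mathsf v,\qquad X_0=e^{it|D|}\big(e^{-i\mu x_1}\mathsf a_0(0)\big).
\]
Let $X$ be the complex solution, written in coordinates, of the linearisation of \eqref{WM} at $\phi$ with data $X_0[0]$. Then $X_k=(k+1)\Phi_{k+1}(u,\dots,u,X_0[0])$, which has frequency $\mu$ for large $\lambda$. Put $m_k=\mu^{-1}\norm{\partial X_k}_{L^\infty L^2}$. By \eqref{multi}, $m_k\lesssim\mu^C\lambda^{-k\delta}$ with $C$ independent of $k$. So there is $k_0\geq2$ such that $m_k=o(1)$ for each $k>k_0$. Let $m=\max_{k\leq k_0}m_k\geq m_0\approx1$.

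We claim that $m_2=o(1)$. Choose an orthonormal frame on the target which is the standard basis at $0$, and let $W$ consist of the components of $\mu^{-1}\DD X$ in this frame. By \eqref{phik}, $W_k=\mu^{-1}\partial X_k+o(m)$ in $L^\infty L^2$. In particular $W_k(0)=o(m)$ for $k\geq1$. By \eqref{frame}--\eqref{energy}, each Taylor coefficient of $\frac{\mathrm d}{\mathrm dt}\norm{W}_2^2$ is $O(\lambda^{2n}\mu^{-1}m^2)$. Hence, uniformly in $t$,
\[
\sum_{i+j=2k}\langle W_i(t),W_j(t)\rangle=o(m^2),\qquad k\geq1.
\]
Every term other than $\norm{W_k}_2^2$ has an index larger than $k$. Descending induction from $k_0$ gives $m_k=o(m)$ for all $k\geq1$. So $m=m_0$ for large $\lambda$, and the claim follows.

On the other hand, we can compute $X_2$. Since $\Gamma(0)=0$, we have $X_1=0$ and
\[
\Box X_2=-2\mathsf B^\alpha\partial_\alpha X_0+O(\lambda^2|X_0|),\qquad\mathsf B_\alpha=y^l\,\partial_\alpha y^j\,\partial_l\Gamma_j(0).
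\]
Define $\mathsf a_2$ by $(\partial_t+\partial_{x_1})\mathsf a_2=-(\mathsf B_0+\mathsf B_1)\mathsf a_0$ and $\mathsf a_2(0)=0$. The energy inequality for $\Box$ shows that $\norm{\partial(X_k-e^{i\mu(t-x_1)}\mathsf a_k)}_{L^\infty L^2}$ is $O(\lambda^6)$ for $k=0$, and then $O(\lambda^7)$ for $k=2$. As $\nabla\mathsf B=O(\lambda^2)$ and $\mathsf a_0$ is concentrated within $\lambda^{-3}$ of the ray, we obtain, with errors in $L^2$,
\[
\mathsf a_2(1)=-\Big(\int_0^1y^l\dot y^j\dd t\Big)\partial_l\Gamma_j(0)\,\mathsf a_0(1)+o(1)=-c_1\RR_{12}\mathsf a_0(1)+o(1).
\]
Here we used that the part of the integral symmetric in $l,j$ is a boundary term. Therefore $m_2\gtrsim1$, a contradiction. \qed

\section{Frequency decomposition of wave maps}\label{sec:decomp}

Let $0<\eps_0<\eps_1<1$ and suppose that $\norm{(f,g)}_{\XX^s}\leq\eps_0$. For $h\geq0$ we always write $\mu=e^h$, and we let $\phi(h)$ be the solution of \eqref{WM} with data $P_{\leq\mu}(f,g)$. If $\eps_0$ is small, $\phi(0)$ is a smooth solution on $I$, and each of its Sobolev norms is $O(\eps_0)$.

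Suppose that $\phi(h)$ is a smooth solution on $I$ for $0\leq h\leq h_*$. At $h=0$, let $e$ be the pull-back of a fixed orthonormal frame on the target. Extend it to $h>0$ by parallel transport in $h$, with $(t,x)$ fixed. Let $V$ be the components of $\partial_h\phi$ in this frame. From now on a dot denotes $\partial_h$. Since the connection is torsion-free and $\DD_h=\partial_h$,
\begin{equation}\label{hflow}
\dot\psi_\alpha=\DD_\alpha V,\qquad\dot A_\alpha=\RR(V,\psi_\alpha),\qquad\LL V=0.
\end{equation}
The field $V$ plays the part of the Littlewood--Paley piece of the solution at frequency $\mu$. With $\mathbf V=(V,\mu^{-1}\DD V)$, consider the bounds
\begin{equation}\tag{B}\label{B}
\begin{aligned}
\norm{\mathbf V}_{L^2L^\infty}&\leq\eps_1\mu^{-\frac12+2\delta},\\
\norm{\mathbf V}_{L^\infty_{t,x}}&\leq\eps_1\mu^{-\gamma},\\
\norm{\mathbf V}_{L^\infty L^2}+\mu^{-\ell}\norm{\mathbf V}_{L^p_{t,x}}&\leq\eps_1\mu^{-\frac n2+\delta_1},\\
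\norm{\DD V}_{L^p_{t,x}}&\leq\eps_1\mu^{1-\frac n2+\ell+4\delta}.
\end{aligned}
\end{equation}

\begin{thm}\label{thm:boot}
Let $\eps_1$ be sufficiently small. If \eqref{B} holds for $0\leq h\leq h_*$, then it holds there with $C\eps_0^{1/2}$ in place of $\eps_1$, where $C$ is independent of $h_*$, $\eps_0$ and $\eps_1$.
\end{thm}

We record its consequence before giving the proof.

\begin{cor}\label{cor:boot}
If $\eps_1$, and then $\eps_0$, are sufficiently small, then $\phi(h)$ is a smooth solution on $I$ and \eqref{B} holds for every $h\geq0$.
\end{cor}

\begin{proof}
Consider the set of $h_*$ such that both statements hold on $[0,h_*]$. It contains $0$. It is open in $[0,\infty)$, by Theorem \ref{thm:boot} and smooth dependence on the data. It is closed, because \eqref{hflow} and \eqref{B} give $|\partial\phi(h)|\lesssim\mu$, and this controls all Sobolev norms.
\end{proof}

In Sections \ref{sec:coeff}--\ref{sec:V} we assume \eqref{B} on $[0,h_*]$ and take $h\leq h_*$.

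\section{Boundedness results for the coefficients}\label{sec:coeff}

Integrating \eqref{hflow} in $h$ and using \eqref{B}, we find
\begin{equation}\label{psi}
\begin{gathered}
\norm{\psi}_{L^2L^\infty}\lesssim\eps_1\mu^{\frac12+2\delta},\qquad\norm{\psi}_{L^\infty L^2}\lesssim\eps_1\mu^{\delta_1},\\
|\psi|\lesssim\eps_1\mu^{1-\gamma},\qquad|A|\lesssim\eps_1\mu^{1-2\gamma}.
\end{gathered}
\end{equation}
We first show that frequencies much larger than $\mu$ play no role.

\begin{lem}\label{lem:high}
Let $\Lambda=\mu^{1+5\delta}$ and $Y=(\psi,\mu V,\DD V)$. For every $k\geq0$,
\[
|\partial^k(Y,A,\dot A,\mu e)|\lesssim\mu\Lambda^k,\qquad\norm{\partial^k(Y,A,\dot A)}_{L^\infty L^2}\lesssim\Lambda^{k+2},
\]
and $\partial^k\dot Q$ is $O(\Lambda^{k+3})$ in $L^\infty L^2$ and in $L^\infty_{t,x}$.
\end{lem}

\begin{proof}
Put $\Lambda_0=\mu^{1+4\delta}$. We know that $Y$ is $O(\mu)$ in $L^\infty_{t,x}$ and $L^\infty L^2$, and that $\norm{Y}_{L^2L^\infty}^2\lesssim\Lambda_0$. Write $\DD_x$ for spatial covariant derivatives and $*$ for contractions. The Gagliardo--Nirenberg inequalities, which are proved by integration by parts for any metric connection \cite[Section 12]{Ha}, give
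\begin{equation}\label{moser}
\Big\Vert\prod_{i=1}^r|\DD_x^{j_i}F|\Big\Vert_2\lesssim\norm{F}_\infty^{r-1}\norm{\DD_x^{j_1+\dots+j_r}F}_2,
\end{equation}
with a constant independent of $A$.

The field $Z=\psi$ solves \eqref{system} with $\mathcal E=0$, and $Z=\DD V$ solves it with $\mathcal E=\RR*\psi*\psi*V$. By \eqref{frame}, $\DD_x^kZ$ solves it with right-hand side
\[
\DD_x^k\mathcal E+\sum_{i<k}\DD_x^i(\RR*\psi*\psi*\DD_x^{k-1-i}Z).
\]
The commutator terms contain only $k-1$ derivatives, so Gronwall's inequality will not be needed. A computation in coordinates shows that $\norm{\DD_x^kY}_2\lesssim\mu^{k+1}$ at $t=0$. Let $x_k$ and $y_k$ be the $L^\infty L^2$ norms of $\DD_x^k\psi$ and $\DD_x^kY$. From \eqref{energy} and \eqref{moser} we get, for $k\geq1$,
\begin{align*}
x_k&\lesssim\mu^{k+1}+\Lambda_0\sum_{j<k}\mu^jx_{k-1-j},\\
y_k&\lesssim\mu^{k+1}+\Lambda_0\sum_{j<k}\mu^jy_{k-1-j}+\mu\sum_{j\leq k}\mu^jx_{k-j}.
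\end{align*}
Here $j$ counts the derivatives falling on $\RR$. The last sum accounts for the terms of $\DD_x^k\mathcal E$ in which $V$ is not differentiated, and $\DD_x^k(\mu V)$ was estimated directly by $\mu y_{k-1}$. By induction, $x_k\lesssim\Lambda_0^{k+1}$ and $y_k\lesssim\Lambda_0^{k+2}$.

The inequality $|\nabla|F||\leq|\DD_xF|$ and Sobolev embedding now give $|\DD_x^kY|\lesssim\Lambda_0^{k+n+2}$. Landau's inequality $\norm{\DD_xF}_\infty^2\lesssim\norm{F}_\infty\norm{\DD_x^2F}_\infty$ holds by parallel transport along lines. Interpolating between $|Y|\lesssim\mu$ and a very high derivative, we get $|\DD_x^kY|\lesssim\mu\Lambda^k$.

Covariant time derivatives are converted into spatial ones by \eqref{system} and \eqref{frame}, at the cost of one factor $\Lambda$ each. To pass to $\partial=\DD-A$, use induction on $k$. The bounds for $\partial^jA$, $j<k$, give those for $\partial^kY$ and $\partial^ke$, as well as $|\partial^k\RR|\lesssim\Lambda^k$. These give the bounds for $\partial^k\dot A$ by \eqref{hflow}, and those for $\partial^kA$ by integration in $h$. The bound for $\dot Q$ follows from \eqref{jacobi}.
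\end{proof}

Let $A^{(1)}$ be the value of $A$ at $h=0$. For dyadic $\lambda\geq2$, let $A^{(\lambda)}$ be the integral of $\dot A(h')$ over $\{h'\leq h:\lambda/2\leq e^{h'}\leq\lambda\}$. Define $Q^{(\lambda)}$ in the same way. Then $A=\sum_{\lambda<2\mu}A^{(\lambda)}$ and $Q=\sum_{\lambda<2\mu}Q^{(\lambda)}$, and each $A^{(\lambda)}$ is antisymmetric.

\begin{lem}\label{lem:coeff}
If $H$ is $A^{(\lambda)}$ or $\lambda^{-1}Q^{(\lambda)}$, then for every $k\geq0$ the function $H_k=\lambda^{-k(1+6\delta)}\partial^kH$ satisfies
\begin{equation}\label{coeff}
\norm{H_k}_{L^1L^\infty}\lesssim\eps_1\lambda^{4\delta},\quad\norm{H_k}_{L^2_{t,x}}\lesssim\eps_1\lambda^{-b+O(\delta_1)},\quad|H_k|\lesssim\eps_1\lambda^{1-2\gamma}.
\end{equation}
Moreover
\begin{equation}\label{div}
Q^{(\lambda)}=\partial^\alpha B^{(\lambda)}_\alpha+E^{(\lambda)},\qquad\norm{B^{(\lambda)}}_{L^\infty L^2}+\norm{E^{(\lambda)}}_{L^2_{t,x}}\lesssim\eps_1\lambda^{-1/4}.
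\end{equation}
If $n=2$, then in addition
\begin{equation}\label{plane}
\norm{A^{(\lambda)}}_{L^\infty L^2}\lesssim\lambda^{-1/4},\qquad\norm{Q}_{L^2_{t,x}}+\norm{\partial^\alpha A_\alpha}_{L^2_{t,x}}\lesssim\mu^{8\delta}.
\end{equation}
\end{lem}

\begin{proof}
The case $\lambda=1$ is clear. Put $\mathcal T=|V||\psi|(|\psi|+|A|)$. By \eqref{hflow} and $\DD^\alpha\psi_\alpha=0$,
\begin{equation}\label{dots}
\begin{aligned}
\partial^\alpha\dot A_\alpha&=\RR(\DD^\alpha V,\psi_\alpha)+O(\mathcal T),\\
\dot J&=\RR(\cdot,\DD^\alpha V)\psi_\alpha+\RR(\cdot,\psi_\alpha)\DD^\alpha V+O(\mathcal T).
\end{aligned}
\end{equation}
Hence $|\dot A|+\mu^{-1}|\dot Q|\lesssim|\mathbf V||\psi|$. By \eqref{B} and \eqref{psi}, this product is $O(\eps_1^2\mu^{4\delta})$ in $L^1L^\infty$ and $O(\eps_1^2\mu^{1-2\gamma})$ pointwise. We claim that it is $O(\eps_1^2\mu^{-b+O(\delta_1)})$ in $L^2_{t,x}$.

For $n=2$ the claim follows from $\norm{\psi}_{L^4_{t,x}}\lesssim\eps_1\mu^{4\delta}$, a consequence of the last line of \eqref{B}. For $n\geq3$, write $\psi=\psi(h_1)+\int_{h_1}^h\DD V\dd h'$ with $h_1=(1-8\gamma/3)h$. For the first term, the $L^\infty L^2$ bound for $\mathbf V$ and the $L^2L^\infty$ bound for $\psi(h_1)$ give the claim. For the second, interpolation between $L^p$ and $L^\infty$ gives $\norm{\DD V(h')}_{L^{n+1}_{t,x}}\lesssim\eps_1e^{(-\gamma+\delta_1)h'}$. Since $1/p+1/(n+1)=1/2$, the resulting power of $\mu$ is
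\[
-\tfrac{n-1}2-\gamma-\gamma\big(1-\tfrac{8\gamma}3\big)+O(\delta_1)\leq-b+O(\delta_1),
\]
as $\gamma\leq1/4$. This proves the claim. Now \eqref{coeff} follows from Lemma \ref{lem:high}, from \eqref{interp} with $k'$ large, and from integration in $h$.

For $n\geq3$ we have $b\geq4/3$, so \eqref{div} holds with $B^{(\lambda)}=0$. Let $n=2$. Using $\DD^\alpha\psi_\alpha=0$ once more in \eqref{dots}, we get $\dot Q=\partial^\alpha B_\alpha+O(\mathcal T)$ with
\[
B_\alpha=\dot A_\alpha+\RR(\cdot,V)\psi_\alpha+\RR(\cdot,\psi_\alpha)V.
\]
Since $|V|\leq\eps_1\mu^{-1/3}$, both $B$ and $\dot A$ are $O(\eps_1\mu^{-1/4})$ in $L^\infty L^2$ and in $L^4_{t,x}$. So $\norm{A}_{L^4_{t,x}}\lesssim1$, and then $\norm{\mathcal T}_{L^2_{t,x}}\lesssim\eps_1\mu^{-1/4}$. Finally, $|\DD V||\psi|$ is $O(\mu^{8\delta})$ in $L^2_{t,x}$. Integration in $h$ gives \eqref{div} and \eqref{plane}.
\end{proof}

\section{Boundedness results for the linearised equation}\label{sec:lin}

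Our bound for $A$ in $L^1L^\infty$ grows with $\mu$, so the usual energy estimate would lose an exponential factor. Antisymmetry allows us to avoid this.

\begin{prop}\label{prop:lin}
If $\eps_1$ is small, then for all $v\in C^\infty(I;H^\infty)$,
\[
\norm{v}_S\lesssim\norm{v[0]}_{H^\sigma\times H^{\sigma-1}}+\norm{\LL v}_\NN.
\]
\end{prop}

The proof occupies this section. Let $F$ be a spatial translate of $Q^{(\lambda)}$, $\partial A^{(\lambda)}$ or $\lambda A^{(\lambda)}$, and let $u$ have frequency $\nu$. The first two bounds in \eqref{coeff} give
\begin{equation}\label{product}
\begin{aligned}
\norm{F\mathbf u}_{L^1L^2}&\lesssim\eps_1(\lambda\nu)^{O(\delta_1)}\min(\lambda,\lambda^{1-b}\nu^a)\norm{u}_{S_\nu}\\
&\leq\eps_1(\lambda\nu)^{O(\delta_1)}\nu^{a/b}\norm{u}_{S_\nu},
\end{aligned}
\end{equation}
since $b\geq1$. Recall that $a/b<1$.

\subsection{A single frequency}

Put $\mathcal A_\nu=P_{\leq\nu/32}\sum_{\lambda\leq\nu}A^{(\lambda)}$ for $\nu\geq32$, and $\mathcal A_\nu=0$ otherwise. We claim that, if $u=P_\nu v$ and $(\Box+2\mathcal A_\nu\cdot\partial)u=G$, then
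\begin{equation}\label{single}
\norm{u}_{S_\nu}\lesssim\norm{\mathbf u(0)}_2+\nu^{4\delta}\norm{\Box^{-1}G}_{S_\nu}.
\end{equation}
We may assume that $\nu\geq32$. The function $u_1=u-\Box^{-1}G$ has the same data as $u$, and solves the same equation with source $G_1=-2\mathcal A_\nu\cdot\partial\Box^{-1}G$. All these functions have frequency $\nu$, and $\nu^{-1}\norm{G_1}_{L^1L^2}\lesssim\nu^{4\delta}\norm{\Box^{-1}G}_{S_\nu}$.

Apply \eqref{energy} to $Z=(\partial+\mathcal A_\nu)u_1$, with the connection $\mathcal A_\nu$. Since $|\mathcal A_\nu|\lesssim\eps_1\nu^{1-2\gamma}$, we have $\norm{Z}_2\approx\nu\norm{\mathbf u_1}_2$, and so
\[
\norm{\mathbf u_1}_{L^\infty L^2}\lesssim\norm{\mathbf u(0)}_2+\nu^{-1}\norm{G_1}_{L^1L^2}+\nu^{-1}\norm{(|\partial\mathcal A_\nu|+|\mathcal A_\nu|^2)u_1}_{L^1L^2}.
\]
The last term is $O(\eps_1\norm{u_1}_{S_\nu})$, by \eqref{product} and \eqref{coeff}. Next apply Lemma \ref{lem:str} with $\mathcal A_\nu\cdot\partial u_1$ treated as a source. This loses $\nu^{4\delta}$, which the weights $\nu^{-\delta_1}$ in $S_\nu$ absorb. Thus $\norm{u_1}_{S_\nu}\lesssim\norm{\mathbf u_1}_{L^\infty L^2}+\nu^{-1}\norm{G_1}_{L^1L^2}$, and \eqref{single} follows for small $\eps_1$.

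\subsection{The error terms}

We have $(\Box+2\mathcal A_\nu\cdot\partial)P_\nu v=P_\nu\LL v-\mathcal R_\nu$, where
\[
\mathcal R_\nu=P_\nu(2A\cdot\partial v+Qv)-2\mathcal A_\nu\cdot\partial P_\nu v.
\]
Since $\norm{v}_S$ is finite, by \eqref{single} it suffices to show that $\nu^{\sigma+\delta_1}\norm{\Box^{-1}\mathcal R_\nu}_{S_\nu}\lesssim\eps_1$ when $\norm{v}_S=1$. Split $v$ into the pieces $v'=P_{\nu'}v$, and the coefficients into the pieces indexed by $\lambda$. Put $m=\max(\nu,\nu')$ and $K_0=4(n+3)$. We estimate the contributions to this quantity in three cases.

\subsubsection*{The case $\lambda>m^{K_0}$}
By \eqref{div},
\[
Q^{(\lambda)}v'=\partial^\alpha(B^{(\lambda)}_\alpha v')-B^{(\lambda)}\cdot\partial v'+E^{(\lambda)}v'.
\]
Also $\norm{A^{(\lambda)}}_{L^2_{t,x}}\lesssim\eps_1\lambda^{-1/4}$. By \eqref{crude}, Lemma \ref{lem:str} and Bernstein's inequality, the contribution is $O(\eps_1\lambda^{-1/4}m^{n+2})$. The sum over $\lambda$ is $O(\eps_1m^{-1})$.

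\subsubsection*{The case $\lambda\leq m^{K_0}$ and $\nu/8\leq\nu'\leq8\nu$}
The terms containing $Q^{(\lambda)}$ are covered by \eqref{product}. So are those containing $A^{(\lambda)}$ if $\lambda>\nu$ or $\nu<32$. The remaining ones are twice
\[
[P_\nu,A^{(\lambda)}]\cdot\partial v'+\big((1-P_{\leq\nu/32})A^{(\lambda)}\big)\cdot\partial P_\nu v'.
\]
This is an average, with bounded total mass, of products of translates of $\nabla A^{(\lambda)}$ and $\nu^{-1}\partial v'$, so \eqref{product} applies again. The total contribution is $O(\eps_1m^{a/b-1+O(\delta_1)})$.

\subsubsection*{The case $\lambda\leq m^{K_0}$ and $\nu'\notin[\nu/8,8\nu]$}
Now $P_\nu v'=0$, and we may apply $1-P_{\leq m/8}$ to the coefficients. Use \eqref{coeff} with $k=n$ for $\lambda\leq m$, and with $k=0$ otherwise. This gives
\[
\sum_{\lambda\leq m^{K_0}}\norm{(1-P_{\leq m/8})(mA^{(\lambda)},Q^{(\lambda)})}_{L^2_{t,x}}\lesssim\eps_1m^{1-b+O(\delta_1)}.
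\]
If $\nu'<\nu$, place $v'$ in $L^2L^\infty$ and the product in $L^1L^2$. If $\nu'>\nu$, place $v'$ in $L^\infty L^2$ and the product in $L^2L^1$. Up to the factor $\eps_1m^{O(\delta_1)}$, the contributions are
\[
\nu^{\sigma-b}(\nu')^{a-\sigma}\qquad\text{and}\qquad\nu^{\sigma+a-1}(\nu')^{1-b-\sigma}
\]
respectively. Both are at most $m^{a-b}$, because $a>\sigma$ and $a+\sigma>1$.

In each case we have gained a negative power of $m$, so the sum over $\nu'$ is $O(\eps_1)$. This proves Proposition \ref{prop:lin}. \qed

\section{Boundedness results for $V$}\label{sec:V}

\begin{prop}\label{prop:split}
We can write $\eps_0^{-1}\mu^sV=z+w$, where $\norm{w}_S\lesssim\mu^{9\delta}$, the function $z$ has frequency $\mu$, and $\mathbf z=(z,\mu^{-1}\partial z)$ satisfies
\begin{equation}\label{z}
\norm{\mathbf z}_{L^\infty L^2}\lesssim1,\qquad\norm{\mathbf z}_{L^\infty_{t,x}}\lesssim\mu^{\frac{n-1}2+\delta},\qquad\norm{\mathbf z}_{L^p_{t,x}}\lesssim\mu^{\ell+3\delta}.
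\end{equation}
\end{prop}

For bounded $\mu$ we take $z=0$ and apply Proposition \ref{prop:lin}. In the next three subsections $\mu$ is therefore large.

\subsection{The initial data}

Let $(f',g')=\eps_0^{-1}\mu^s\partial_hP_{\leq\mu}(f,g)$. These functions have spectrum in $\mu\leq|\xi|\leq2\mu$, and $f'$ and $\mu^{-1}g'$ are $O(1)$ in $L^2\cap L^\infty$. At $t=0$ we have $|\psi|\lesssim\mu^\delta$, since $s\geq1-\delta$. Thus $|\dot A|\lesssim\mu^{\delta-s}$ and $|A|\lesssim1$ there. So the matrix $\Theta(x)$ which converts coordinates to frame components at $t=0$ is bounded, and $|\nabla\Theta|\lesssim\mu^\delta$. Hence, with errors in $H^1\times L^2$,
\[
\eps_0^{-1}\mu^sV[0]=\Theta(f',g')+O(\mu^\delta)=(P_{\leq\mu/4}\Theta)(f',g')+O(\mu^\delta).
\]
The main term equals $\mathrm{Re}\,(f_*,i|D|f_*)$ for some $f_*$ of frequency $\mu$ which is $O(1)$ in $L^2\cap L^\infty$. By Lemma \ref{lem:C}(a), $\norm{f_*}_\CC\lessapprox1$.

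\subsection{The approximate solution}

Put $\kappa=\mu^{4/9}$ and $\varrho=\mu^{9/20}$, and let
\[
A^\flat=\sum_{\lambda\leq\kappa}A^{(\lambda)},\qquad\LL^\flat=\Box+2A^\flat\cdot\partial.
\]
By \eqref{coeff}, for $k\geq0$,
\begin{equation}\label{flat}
\norm{A^\flat}_{L^1L^\infty}\lesssim\mu^{2\delta},\qquad\norm{\partial^{k+1}A^\flat}_{L^1L^\infty}+\norm{\partial^kA^\flat}_{L^\infty_{t,x}}\lesssim\varrho^{k+1}.
\end{equation}
For $\omega=\xi/|\xi|$, let $L=\partial_t-\omega\cdot\nabla$ and $A^\flat_L=A^\flat_0-\sum_j\omega_jA^\flat_j$. Then
\[
\LL^\flat(e^{ix\cdot\xi+it|\xi|}U)=e^{ix\cdot\xi+it|\xi|}\big(2i|\xi|(L+A_L^\flat)U+\LL^\flat U\big).
\]
Define matrices $U_j(t,x,\omega)$ by
\[
(L+A^\flat_L)U_0=0,\qquad(L+A^\flat_L)U_{j+1}=\tfrac i2\LL^\flat U_j,
\]
with $U_0$ equal to the identity and $U_{j+1}=0$ at $t=0$.

In the variable $y=x+t\omega$ these are ordinary differential equations in $t$. Their propagator is orthogonal, because $A^\flat_L$ is antisymmetric. Differentiating them in $(y,\omega)$ and using \eqref{flat}, we get by induction
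\[
|\partial^k_{t,x,\omega}U_j|\lesssim\varrho^{2j+k},
\]
where time derivatives are read off from the equations. The point is that the size of $\norm{A^\flat}_{L^1L^\infty}$ does not enter the bound for $U_0$.

Let $U$ be $\sum_{j=0}^{10}|\xi|^{-j}P_{\leq\mu^{1/2}}U_j$, multiplied by an annular cut-off in $\xi$ equal to one on the spectrum of $f_*$. As $\varrho^2/\mu=\mu^{-1/10}$, the projection changes each $U_j$ and its derivatives by less than any power of $\mu^{-1}$, and $\varrho^{-k}\partial^kU\in\Sigma$ uniformly in $t$. We set
\[
z_*=U(t,x,D)e^{it|D|}f_*,\qquad z=\mathrm{Re}\,z_*.
\]
The amplitude of $\LL^\flat z_*$ is $\varrho^2(\varrho^2/\mu)^{10}$ times an element of $\Sigma$, so
\begin{equation}\label{wkb}
\norm{\LL^\flat z_*}_{L^\infty L^2}\lesssim1.
\end{equation}
Also $z_*[0]=(f_*,i|D|f_*+\partial_tU(0,x,D)f_*)$, and the last term is $O(\varrho\mu^{\sigma-1})=O(1)$ in $H^{\sigma-1}$. Hence $w=\eps_0^{-1}\mu^sV-z$ satisfies
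\begin{equation}\label{wdata}
\norm{w[0]}_{H^\sigma\times H^{\sigma-1}}\lesssim\mu^\delta.
\end{equation}

Let $\zeta$ be $z_*$ or $\mu^{-1}\partial_\alpha z_*$. Then $\zeta=q(t,x,D)e^{it|D|}f_*$ with $q$ as in Lemma \ref{lem:C}(c). By Taylor's formula, the amplitude of $(\partial_t-i|D|)\zeta$ is
\[
\partial_tq-i(|\xi+D_x|-|\xi|)q=Lq+(\varrho^2/\mu)q_1,\qquad q_1\in\Sigma.
\]
By the transport equations, $Lq+A^\flat_Lq\in\Sigma$. So each seminorm in $\Sigma$ of this amplitude has time integral $O(\mu^{2\delta})$, by \eqref{flat}. Lemma \ref{lem:C}(c) now gives
\begin{equation}\label{zeta}
\norm{\zeta}_{L^\infty L^2}\lesssim1,\qquad\norm{\zeta}_{L^\infty\CC}\lessapprox1,\qquad\norm{\zeta}_\WW\lessapprox\mu^{2\delta},
\end{equation}
and \eqref{z} follows from \eqref{Lp}.

\subsection{The remainder}

Since $\LL w=-\mathrm{Re}\,\LL z_*$, Proposition \ref{prop:split} will follow from Proposition \ref{prop:lin} and \eqref{wdata} once we show that
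\begin{equation}\label{error}
\norm{\LL z_*}_\NN\lesssim\mu^{9\delta}.
\end{equation}
Write
\[
\LL z_*=\LL^\flat z_*+\sum_{\lambda\leq\kappa}Q^{(\lambda)}z_*+\sum_{\kappa<\lambda<2\mu}\big(2A^{(\lambda)}\cdot\partial z_*+Q^{(\lambda)}z_*\big).
\]
Anything which is $O(1)$ in $L^1L^2$ is acceptable, and by \eqref{wkb} this includes the first term. Up to such an error, the first sum has frequency $\mu$, by \eqref{coeff}. Its $L^1L^2$ norm is $O(\varrho)$, so it contributes $O(\mu^{\sigma+\delta_1-1}\varrho)=O(1)$.

The second sum consists of terms $\mu H\zeta$, with $H$ satisfying \eqref{coeff} and $\zeta$ satisfying \eqref{zeta}. Up to an error smaller than any power of $\mu^{-1}$, we may assume that $H$ has spectrum in $|\eta|\lesssim\lambda^{1+7\delta}$.

Suppose first that $\lambda^{1+7\delta}\ll\mu$. Corollary \ref{cor:bil} gives
\[
\norm{\mu H\zeta}_\NN\lesssim\mu^{\sigma+O(\delta_1)}\big(\beta_\lambda\lambda^{-b}+\mu^{-2\gamma}\big).
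\]
For $n=2$, $\beta_\lambda\lambda^{-b}=\lambda^{-1}+\mu^{-1/2}\lesssim\mu^{-4/9}=\mu^{-4\gamma/3}$. For $n\geq3$,
\[
\beta_\lambda\lambda^{-b}=\lambda^{-\frac12-\frac{4\gamma}3}+\lambda^{\frac12-\frac{4\gamma}3}\mu^{-\frac12}\lesssim\mu^{-\frac{4\gamma}3},
\]
because $\lambda\geq\mu^{4/9}$ and $\gamma\leq1/4$. As $\sigma<4\gamma/3$, these terms sum to $O(1)$.

For the remaining $\lambda$ we have $\norm{\mu H}_{L^2_{t,x}}\lesssim\mu^{1-b+O(\delta_1)}$. The dual form of \eqref{morrey} and Lemma \ref{lem:str} give, for any $F$,
\begin{equation}\label{dual}
\nu^{\sigma+\delta_1}\norm{\Box^{-1}P_\nu(F\zeta)}_{S_\nu}\lessapprox\nu^{\sigma+\delta_1-1}\min(\nu,\mu)^{\frac{n-1}2}\norm{F}_{L^2_{t,x}}.
\end{equation}
Take $F=\mu H$. If $n\geq3$, the right-hand side is $O(\mu^{\sigma-4\gamma/3+O(\delta_1)})$ for all $\nu$, and \eqref{error} is proved. If $n=2$, it is $O(\nu^{-1/10+\delta_1}\mu^{O(\delta_1)})$, which suffices for $\nu\geq\mu^{1/30}$.

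Finally, let $n=2$ and $\nu<\mu^{1/30}$. Here we estimate $P_\nu\LL z_*$ as a whole. Since $P_\nu\Box z_*=0$,
\[
P_\nu\LL z_*=2\partial^\alpha P_\nu(A_\alpha z_*)+P_\nu\big((Q-2\partial^\alpha A_\alpha)z_*\big).
\]
By \eqref{dual} and \eqref{plane}, the second term contributes $O(\mu^{9\delta})$. In the first, only frequencies of $A$ comparable to $\mu$ matter, so the $A^{(\lambda)}$ with $\lambda\leq\mu^{1/2}$ are negligible by \eqref{coeff}. Thus \eqref{plane} and Bernstein's inequality give $\norm{P_\nu(Az_*)}_{L^\infty L^2}\lesssim\nu\mu^{-1/8}$. By \eqref{crude} the contribution is $O(\nu^3\mu^{-1/8})=O(1)$. This proves \eqref{error} and Proposition \ref{prop:split}. \qed

\subsection{Proof of Theorem \ref{thm:boot}}

We have $V=\eps_0\mu^{-n/2+\delta}(z+w)$. Since $\mu^{-1}|AV|\lesssim\mu^{-2\gamma}|V|$, it is enough to prove the improved bounds with $\partial V$ in place of $\DD V$. By \eqref{z}, the contribution of $z$ satisfies all four with constant $O(\eps_0)$.

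For $\nu\gg\mu^{1+6\delta}$ we have $P_\nu z=0$. Each norm of $P_\nu V$ in question is then $O(\eps_0\nu^C)$ by Proposition \ref{prop:split}, and $O(\nu^{-k})$ for all $k$ by Lemma \ref{lem:high}. It is therefore $O(\eps_0^{1/2}\nu^{-k})$ for all $k$, which is acceptable.

Let $w'$ be the sum of the other Littlewood--Paley pieces of $w$, and $\mathbf w'=(w',\mu^{-1}\partial w')$. From $\norm{w}_S\lesssim\mu^{9\delta}$ and Bernstein's inequality,
\[
\norm{\mathbf w'}_{L^2L^\infty}\lesssim\mu^{a-\sigma+O(\delta_1)},\quad\norm{\mathbf w'}_{L^\infty_{t,x}}\lesssim\mu^{\frac n2-\sigma+O(\delta_1)},\quad\norm{\mathbf w'}_{L^\infty L^2}\lesssim\mu^{9\delta}.
\]
These suffice, because $a-\sigma<(n-1)/2$, $\sigma>\gamma$ and $10\delta\leq\delta_1$. As for $L^p$, note that $a'-\sigma<\ell$ in all dimensions; for $n=2$ this reads $3/8<2/5$. Hence
\[
\norm{w'}_{L^p_{t,x}}\lesssim\mu^{\ell+9\delta},\qquad\mu^{-1}\norm{\partial w'}_{L^p_{t,x}}\lesssim\mu^{a'-\sigma+O(\delta_1)}\leq\mu^\ell.
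\]
This gives the remaining bounds. \qed

\section{Passage to the limit}\label{sec:limit}

\subsection{Small data}

Let $\mathcal B$ be the closed ball of radius $\eps_0$ in $\XX^s$, with $\eps_0$ as in Corollary \ref{cor:boot}. The following estimates are uniform over $\mathcal B$.

We have $|\partial_h\phi|\lesssim\eps_1\mu^{-\gamma}$ and $|\partial\phi(h)|\lesssim\mu^{1-\gamma}$. So $\phi(h)$ converges uniformly, as $h\to\infty$, to a map $\phi(\infty)$ which is H\"older continuous of order $\gamma$ and satisfies $|\phi(\infty)|\lesssim\eps_1$. In the same way, $|\dot e|\lesssim\mu^{-\gamma}$ and $|\partial e|\lesssim\mu^{1-\gamma}$ show that the frames $e(h)$ are bounded in $C^\gamma$.

We claim that
\begin{equation}\label{sobolev}
\norm{\partial\partial_h\phi}_{L^\infty H^{r-1}}\lesssim\mu^{r-s},\qquad1-\gamma/2\leq r\leq n.
\end{equation}
Indeed, $\partial\partial_h\phi=e\,\partial V+(\partial e)V$. Proposition \ref{prop:split} and Lemma \ref{lem:high} give $\norm{\partial V}_{L^\infty H^{r-1}}\lesssim\mu^{r-s}$ in this range, and $\norm{V}_{L^\infty L^2}\lesssim\mu^{-s+\delta_1}$. By \eqref{interp}, $|\partial^ke|\lesssim\mu^{k-\gamma+O(\delta_1)}$ for $1\leq k\leq n$. For $r=n$, \eqref{sobolev} follows from the Leibniz rule. For $r=1-\gamma/2$, we estimate $(\partial e)V$ in $L^2$ and use that $C^\gamma$ functions are multipliers of $H^{-\gamma/2}$. Interpolation gives the other values of $r$.

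Thus $(\phi(h),\partial_t\phi(h))$ converges in $C(I;H^r\times H^{r-1})$ for every $r<s$, uniformly over $\mathcal B$. Give $\mathcal B$ the topology of $L^2\times H^{-1}$. For fixed $h$, the smooth solution $\phi(h)$ depends continuously on the data in $\mathcal B$, by the classical theory. Hence so does $\phi(\infty)$, both in the uniform norm and in these Sobolev norms.

If in addition $f,g\in H^\infty$, then $V[0]$ is $O(\mu^{-k})$ in $H^1\times L^2$ for all $k$. By Proposition \ref{prop:lin}, the same is true of $\norm{\partial_h\phi}_{L^\infty L^2}$. By Lemma \ref{lem:high} and \eqref{interp}, it is then true of all derivatives of $\partial_h\phi$. So $\phi(h)$ converges in $C^\infty(I;H^\infty)$, and $\phi(\infty)$ is the smooth solution with data $(f,g)$.

\subsection{Proof of Theorem \ref{thm:main}}

For each $y\in M$ take a normal chart $\Psi_y$ centred at $y$, and extend the metric from a fixed small ball to a metric on $\R^d$ as in Section \ref{sec:prelim}. By compactness, all constants above can be taken independent of $y$.

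Let $(\phi_0,\phi_1)$ be a datum of class $C^s$ and size at most $K'$. For $x_0\in\R^n$, $y=\phi_0(x_0)$ and small $\rho>0$, put
\[
(f,g)(x)=\varphi(x)\,\big(\Psi_y(\phi_0),\ \rho\,\mathrm d\Psi_y(\phi_0)\phi_1\big)(x_0+\rho x).
\]
Since $s>1/2$, multiplication maps $C^s\times C^{s-1}$ to $C^{s-1}$. The pair $(f,g)$ is supported in $B(0,2)$ and $f(0)=0$, so $\norm{(f,g)}_{\XX^s}\leq C(K')\rho^{1/2}$. Choose $\rho$ to make this at most $\eps_0/2$. The map constructed in the previous subsection stays in the ball where the metric was not altered. Undoing the scaling, we obtain a map into $M$ on the cone $\{t\geq0,\ t+|x-x_0|<\rho\}$.

For smooth data these maps are classical solutions. By finite speed of propagation they patch together to a smooth wave map on $[0,T]\times\R^n$, with $T=\rho/2$.

Suppose that data of size at most $K'$ converge in distributions. Then they converge locally in $C^{s'}\times C^{s'-1}$ for $1/2<s'<s$. In the chart belonging to the limit, the localised data eventually lie in $\mathcal B$ and converge in $L^2\times H^{-1}$. So the corresponding maps converge on each cone.

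Finally, let $\pi$ be the nearest-point projection onto $M$. A datum of size at most $K$ is the limit, as $\lambda\to\infty$, of the smooth data
\[
\phi_0^\lambda=\pi(P_{\leq\lambda}\phi_0),\qquad\phi_1^\lambda=\Pi(\phi_0^\lambda)P_{\leq\lambda}\phi_1,
\]
whose size is at most some $K'=C(K)$. Hence its local maps are limits of smooth wave maps, and so they are independent of the chart and patch together as well. Properties (i)--(iii) now follow from the previous subsection, and negative times are obtained by time reversal. \qed

\begin{thebibliography}{99}

\bibitem{BD} J.~Bourgain and C.~Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. \textbf{182} (2015), 351--389.

\bibitem{Br} B.~Bringmann, \emph{Almost sure local well-posedness for a derivative nonlinear wave equation}, Int. Math. Res. Not. (2021), 8657--8697.

\bibitem{BLS} B.~Bringmann, J.~L\"uhrmann and G.~Staffilani, \emph{The wave maps equation and Brownian paths}, arXiv:2111.07381.

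\bibitem{CK} M.~Christ and A.~Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. \textbf{179} (2001), 409--425.

\bibitem{GWZ} L.~Guth, H.~Wang and R.~Zhang, \emph{A sharp square function estimate for the cone in $\R^3$}, Ann. of Math. \textbf{192} (2020), 551--581.

\bibitem{Ha} R.~Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982), 255--306.

\bibitem{HPR} A.~Hassell, P.~Portal and J.~Rozendaal, \emph{Off-singularity bounds and Hardy spaces for Fourier integral operators}, arXiv:1811.11376.

\bibitem{KMT} T.~Kato, A.~Miyachi and N.~Tomita, \emph{Estimates for some bilinear wave operators}, Rev. Mat. Iberoam. \textbf{40} (2024), 1571--1608.

\bibitem{KT} M.~Keel and T.~Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998), 955--980.

\bibitem{KM} S.~Klainerman and M.~Machedon, \emph{Smoothing estimates for null forms and applications}, Duke Math. J. \textbf{81} (1995), 99--133.

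\bibitem{KS} S.~Klainerman and S.~Selberg, \emph{Remark on the optimal regularity for equations of wave maps type}, Comm. Partial Differential Equations \textbf{22} (1997), 901--918.

\bibitem{KLS} J.~Krieger, J.~L\"uhrmann and G.~Staffilani, \emph{Probabilistic small data global well-posedness of the energy-critical Maxwell--Klein--Gordon equation}, arXiv:2010.09528.

\bibitem{Mi} A.~Miyachi, \emph{On some estimates for the wave equation in $L^p$ and $H^p$}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{27} (1980), 331--354.

\bibitem{MSS} G.~Mockenhaupt, A.~Seeger and C.~D.~Sogge, \emph{Wave front sets, local smoothing and Bourgain's circular maximal theorem}, Ann. of Math. \textbf{136} (1992), 207--218.

\bibitem{RRS} S.~Rodr\'iguez-L\'opez, D.~Rule and W.~Staubach, \emph{Global boundedness of multilinear Fourier integral operators}, arXiv:1910.05824.

\bibitem{RS} J.~Rozendaal and R.~Schippa, \emph{Nonlinear wave equations with slowly decaying initial data}, arXiv:2203.06412.

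\bibitem{SSS} A.~Seeger, C.~D.~Sogge and E.~M.~Stein, \emph{Regularity properties of Fourier integral operators}, Ann. of Math. \textbf{134} (1991), 231--251.

\bibitem{SS} J.~Shatah and M.~Struwe, \emph{The Cauchy problem for wave maps}, Int. Math. Res. Not. (2002), 555--571.

\bibitem{Sm} H.~F.~Smith, \emph{A Hardy space for Fourier integral operators}, J. Geom. Anal. \textbf{8} (1998), 629--653.

\bibitem{So} C.~D.~Sogge, \emph{Lectures on non-linear wave equations}, 2nd ed., International Press, 2008.

\bibitem{Tao} T.~Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. \textbf{224} (2001), 443--544.

\bibitem{Tao2} T.~Tao, \emph{Geometric renormalization of large energy wave maps}, Journ\'ees \'Equations aux D\'eriv\'ees Partielles (2004), Exp. XI.

\bibitem{Tat} D.~Tataru, \emph{Rough solutions for the wave maps equation}, Amer. J. Math. \textbf{127} (2005), 293--377.

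\end{thebibliography}

\end{document}
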